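\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hg}{\mathrm{H}}
\newcommand{\Cont}{\operatorname{Cont}_0}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\title{Translated points and large universal covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that the universal cover of a closed contact manifold of dimension $2n-1$ is hyperspherical and that its compact subsets embed in the standard contact sphere. We prove that, for every contact form, every contactomorphism isotopic to the identity has a translated point. It has at least $2n$ of them, unless one lies on a contractible closed Reeb orbit. Moreover the manifold is orderable. No filling is required, and nothing is assumed about the Reeb flow. Together with a theorem of Cant, Kilgore and Zhang, this gives the same conclusions for every universally tight $3$-manifold whose fundamental group is not free. In particular, Sandon's conjecture holds in dimension $3$ for every contact form without contractible closed Reeb orbits.
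\end{abstract}

\section{Introduction}

Throughout, $(\Sigma^{2n-1},\xi)$ is a closed connected cooriented contact manifold with $n\geq2$. Given a contact form $\alpha$ for $\xi$, we write $R_\alpha$ for its Reeb field and $\phi^\alpha_t$ for its Reeb flow. The identity component of the contactomorphism group is $\Cont(\Sigma,\xi)$.

\begin{defn}
Let $\psi$ be a contactomorphism, with $\psi^*\alpha=\rho\alpha$. A \textbf{translated point} of $\psi$ is a point $x$ such that $\rho(x)=1$ and $\phi^\alpha_t(\psi(x))=x$ for some $t\in\R$.
\end{defn}

This notion is due to Sandon \cite{San12}. She conjectured in \cite{San13} that every $\psi\in\Cont(\Sigma,\xi)$ has at least as many translated points as a function on $\Sigma$ must have critical points. Some hypothesis is needed, since Cant \cite{Cant} found contactomorphisms of the standard sphere with no translated points.

Albers and Merry \cite[Theorem 1.4]{AM} proved that translated points exist if $\Sigma$ has an exact filling with non-zero Rabinowitz Floer homology. If that homology is infinite dimensional, they obtained infinitely many, or else one on a closed Reeb orbit. Their existence result has since been extended to certain strong fillings \cite{DUZ} and to finite quotients of fillable manifolds \cite{CKZ}; for lens spaces see also \cite{GKPS}. Without a filling, existence is known when $\xi$ is \textbf{hypertight}, meaning that some contact form has no contractible closed Reeb orbit \cite{AFM,MN}. In that setting there are Betti number bounds for generic $\psi$ \cite{AFM,MN}, and cuplength bounds under further assumptions \cite{AH}.

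We replace these Floer-theoretic and dynamical hypotheses by a condition on the universal cover $X$ of $\Sigma$. We equip $X$ with the lifts of $\alpha$ and of a Riemannian metric.

\begin{defn}
We say that $(\Sigma,\xi)$ has a \textbf{large standard cover} if the following hold.
\begin{itemize}
\item[(E)] Every relatively compact open subset of $X$ has a contact embedding into the standard contact sphere of dimension $2n-1$.
\item[(H)] $X$ is \textbf{hyperspherical}, in the sense of Gromov and Lawson \cite{GL}: for each $\varepsilon>0$ there is a smooth $\varepsilon$-Lipschitz map from $X$ to the unit sphere $S^{2n-1}$ which is constant outside a compact set and has non-zero degree.
\end{itemize}
\end{defn}

Recall that $(\Sigma,\xi)$ is \textbf{universally tight} if $X$ is tight, and \textbf{orderable} if it has no contractible positive loop of contactomorphisms \cite{EP}. Contractible closed orbits are allowed to be multiply covered. Here is our main result.

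\begin{thm}\label{thm:main}
Suppose that $(\Sigma,\xi)$ has a large standard cover, or that it is a universally tight $3$-manifold whose fundamental group is not free. Let $\alpha$ be any contact form for $\xi$. Then:
\begin{enumerate}
\item Every $\psi\in\Cont(\Sigma,\xi)$ has a translated point.
\item Every $\psi\in\Cont(\Sigma,\xi)$ has at least $2n$ translated points, or has a translated point on a contractible closed Reeb orbit.
\item If the union of the closed Reeb orbits has empty interior, then a $C^\infty$-generic $\psi\in\Cont(\Sigma,\xi)$ has infinitely many translated points.
\item $(\Sigma,\xi)$ is orderable.
\end{enumerate}
\end{thm}

There is no non-degeneracy assumption in statement 2. Since $\Sigma$ carries a function with at most $2n$ critical points \cite{Tak}, the number $2n$ is at least the one predicted by Sandon.

\begin{cor}\label{cor}
Let $\alpha$ be a contact form without contractible closed Reeb orbits on a closed connected $3$-manifold. Then every $\psi\in\Cont(\Sigma,\ker\alpha)$ has at least four translated points. Thus Sandon's conjecture holds for $\alpha$.
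\end{cor}

\begin{proof}
By Hofer's theorem \cite{Hof} (see also \cite{CH}), $\ker\alpha$ is universally tight, $\pi_2(\Sigma)=0$, and $\Sigma$ is not covered by $S^3$. Hence $\pi_1(\Sigma)$ is not free, and statement 2 applies.
\end{proof}

\begin{rem}
Theorem \ref{thm:main} applies to every universally tight contact structure on a closed hyperbolic $3$-manifold. It also applies to manifolds which are neither strongly fillable nor hypertight. An example is the connected sum of the standard $S^1\times S^2$ with a tight $T^3$ of positive Giroux torsion; see \cite{Gay,Hof}. Compact quotients of the Heisenberg group have large standard covers in every dimension. So do their contact connected sums with any manifold satisfying (E), because a connected sum of standard spheres is standard and Lemma \ref{lem:sum} gives (H).
\end{rem}

\begin{rem}
Our proof of statement 3 uses only statement 1. It therefore also improves the generic result of \cite{AM}: it suffices that the Rabinowitz Floer homology be non-zero, rather than infinite dimensional, and $\alpha$ may be degenerate.
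\end{rem}

\begin{rem}
A universally tight $3$-manifold with an aspherical prime summand has a large standard cover (Lemma \ref{lem:three}). In the remaining three-dimensional case of Theorem \ref{thm:main}, where $\pi_1(\Sigma)$ is virtually free and has torsion, we simply reduce to \cite{CKZ}. That paper is not used elsewhere.

The only universally tight $3$-manifolds left out are $S^3$ and the connected sums of copies of $S^1\times S^2$. The theorem fails for $S^3$ \cite{Cant,EKP}, and statement 4 fails for $S^1\times S^2$ \cite{HS}. We do not treat the other connected sums, and we do not know whether the alternative in statement 2 can be removed. Nor do we settle the conjecture of Allais and Arlove \cite{AA}, which would deduce statement 1 from orderability alone.
\end{rem}

Let us explain the idea of the proof. We embed a very large piece of $X$ in the sphere and cut off the lifted isotopy. Generating functions, in the style of Chaperon \cite{Cha}, Givental \cite{Giv}, Th\'eret \cite{The} and Sandon \cite{San13}, then attach a space $W(H)$ to each Hamiltonian $H$. We have no control over the embedding. However, trajectories have bounded length in $X$, so changes of $H$ in distant regions do not interact. This gives Mayer--Vietoris sequences, reminiscent of those of Varolgunes \cite{Var}.

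Condition (H) lets us cut $X$ along $2n$ thick walls in succession, and the composition of the $2n$ connecting maps detects the degree. On the other hand, if translated points are isolated, each connecting map pushes a class below one more of the values of $t$ at which they occur. Hence there are at least $2n$ such values. The cutting is modelled on obstructions to positive scalar curvature \cite{GL,Roe}. Covers have been used to prove orderability before, for instance in \cite{EP,CN}.

\section{Proofs}

Put $d:=2n-1$. Homology, denoted $\Hg_*$, has rational coefficients. Contact Hamiltonians depend on a time $s\in[0,1]$, and their differentials are taken in the space variable.

A \textbf{discriminant loop} of a contact Hamiltonian $G$ is a trajectory $\gamma$ of its isotopy such that $\gamma(1)=\gamma(0)$ and the time-one map has conformal factor $1$ at $\gamma(0)$. The last condition reads $\int_0^1(R_\alpha G_s)(\gamma(s))\,ds=0$. For a given isotopy it does not depend on the contact form. We say that $\gamma$ \textbf{meets} a subset of space-time if its graph does.

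We begin on the unit sphere $\Sp\subset\R^{2n}$, with $\alpha_{\rm st}=\frac12(p\,dq-q\,dp)$. Extend each contact Hamiltonian $H$ on $\Sp$ to $\R^{2n}$ homogeneously of degree $2$. Its discriminant loops correspond to rays of non-zero solutions of $\dot q=\partial_pH$, $\dot p=-\partial_qH$ which close up at time $1$.

Fix a $C^2$-bounded convex set of Hamiltonians containing $0$, and take $N\geq2$ large. Then, for each $H$ in this set, the flow over $[j/N,(j+1)/N]$ is $C^1$-close to the identity. So given $(Q,p)$, there is a unique solution on this interval running from a point $(q,p)$ to a point $(Q,P)$. Define
\[
S_j(Q,p):=p\cdot(Q-q)+\int_{j/N}^{(j+1)/N}\big(H-p(s)\cdot\dot q(s)\big)\,ds .
\]
If $H$ depends smoothly on a parameter $\lambda$, the first variation formula gives
\begin{equation}\label{eq:var}
dS_j=(p-P)\,dQ+(Q-q)\,dp,\qquad \partial_\lambda S_j=\int_{j/N}^{(j+1)/N}\partial_\lambda H\,ds,
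\end{equation}
the integral being taken along the solution. For $e=(q_j,p_j)_{j\in\Z/N}$ in the unit sphere $M\subset\R^{2nN}$ set
\[
F_H(e):=\sum_j\big(p_j\cdot(q_j-q_{j+1})+S_j(q_{j+1},p_j)\big),\qquad W(H):=\{F_H>0\}\subset M.
\]
Each $S_j$ is homogeneous of degree $2$ and smooth away from $0$. Hence $F_H$ is $C^{1,1}$, jointly in $e$ and any parameters. From \eqref{eq:var} and Euler's identity we read off three facts.
\begin{itemize}
\item[(F1)] If $H\leq H'$ then $F_H\leq F_{H'}$, so $W(H)\subseteq W(H')$.
\item[(F2)] Critical points of $F_H$ with value $0$ correspond to discriminant loops of $H$.
\item[(F3)] Suppose that $H_\lambda$ is independent of $\lambda$ outside a closed set $C\subseteq[0,1]\times\Sp$, and that $e$ corresponds to a discriminant loop of $H_{\lambda_0}$ which does not meet $C$. Then $\partial_\lambda F$ vanishes near $(e,\lambda_0)$. The same holds in the presence of further parameters.
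\end{itemize}

\begin{lem}\label{lem:deform}
Let $G_\lambda:M\to\R$, $\lambda\in[0,1]$, be a $C^{1,1}$ family. Suppose that $\partial_\lambda G$ vanishes near $\{(e,\lambda):G_\lambda(e)=0,\ dG_\lambda(e)=0\}$. Then there is an isotopy of $M$ carrying $\{G_0>0\}$ to $\{G_\lambda>0\}$. If $G_\lambda$ is non-decreasing in $\lambda$, the inclusion $\{G_0>0\}\subseteq\{G_1>0\}$ is a homotopy equivalence.
\end{lem}

\begin{proof}
Let $\beta$ be a cutoff function equal to $1$ near $0\in\R$. If its support is small enough, the vector field $-\beta(G)\,\partial_\lambda G\,\nabla G/|\nabla G|^2$, extended by zero, is Lipschitz. Along its flow $G$ is constant whenever $|G|$ is small, so the sign of $G$ is preserved. In the monotone case the flow is a homotopy, inside $\{G_1>0\}$, from the inclusion to a homeomorphism.
\end{proof}

By (F2) and (F3), the lemma applies to $F_{H_\lambda}$ whenever no discriminant loop of any $H_\lambda$ meets a closed set outside which the family is constant. We also need a version with two parameters.

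\begin{prop}\label{prop:exc}
Let $H_{\lambda\mu}$, $(\lambda,\mu)\in[0,1]^2$, be a smooth family which is non-decreasing in each parameter. Suppose that it is independent of $\lambda$ outside a closed set $C_1$ and independent of $\mu$ outside a closed set $C_2$. Suppose also that no discriminant loop of any $H_{\lambda\mu}$ meets both $C_1$ and $C_2$. Then, with $W_{\lambda\mu}:=W(H_{\lambda\mu})$, inclusion induces an isomorphism
\[
\Hg_*(W_{10},W_{00})\cong \Hg_*(W_{11},W_{01}).
\]
\end{prop}

\begin{proof}
If the conclusion holds for two adjacent rectangles of parameters, it holds for their union. In the $\mu$-direction this is clear. In the $\lambda$-direction it follows from the exact sequence of a triple and the five lemma. So it suffices to treat rectangles $[\lambda_-,\lambda_+]\times[\mu_-,\mu_+]$ sufficiently close to a given point $(\lambda_0,\mu_0)$.

Write $F_{\lambda\mu}:=F_{H_{\lambda\mu}}$. Let $Z$ be the set of critical points of $F_{\lambda_0\mu_0}$ with value $0$, and let $Z_i\subseteq Z$ consist of those whose loop meets $C_i$. The sets $Z_1,Z_2$ are closed and disjoint. Choose smooth $\beta_i:M\to[0,1]$ with disjoint supports and $\beta_i=1$ near $Z_i$. Put
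\[
F'_{\lambda\mu}:=F_{\lambda_-\mu_-}+\beta_1\,(F_{\lambda\mu_-}-F_{\lambda_-\mu_-})+\beta_2\,(F_{\lambda_-\mu}-F_{\lambda_-\mu_-}).
\]
Then $F'_{\lambda\mu}\leq F_{\lambda\mu}$. By (F3), the two functions agree on a fixed neighbourhood of $Z$ once the rectangle is close to $(\lambda_0,\mu_0)$. Both are then $C^1$-close to $F_{\lambda_0\mu_0}$. Lemma \ref{lem:deform}, applied to their linear interpolation, shows that $\{F'_{\lambda\mu}>0\}\subseteq W_{\lambda\mu}$ is a homotopy equivalence.

At every point one of $\beta_1,\beta_2$ vanishes. So $F'_{\lambda_+\mu_+}$ and $F'_{\lambda_-\mu_-}$ are the maximum and the minimum of $F'_{\lambda_+\mu_-}$ and $F'_{\lambda_-\mu_+}$. The claim for the four sets $\{F'>0\}$ is therefore excision for open sets.
\end{proof}

We call a square $(W_{00},W_{10},W_{01},W_{11})$ satisfying this conclusion \textbf{excisive}. It has a connecting map
\[
\partial:\Hg_*(W_{11})\to\Hg_*(W_{11},W_{01})\cong\Hg_*(W_{10},W_{00})\to\Hg_{*-1}(W_{00}).
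\]
This map is natural for inclusions of excisive squares. It vanishes on classes coming from $W_{10}$ or from $W_{01}$.

\medskip
We now pass to the cover. \emph{Until the end of the proof of Proposition \ref{prop:order}, we assume that $(\Sigma,\xi)$ has a large standard cover.} Fix $T\geq1$ and a smooth family $K_t$, $t\in[-T,T]$, of contact Hamiltonians on $(\Sigma,\alpha)$ with
\begin{equation}\label{eq:sign}
K_{-T}\leq0\leq K_T.
\end{equation}
Fix a constant $\Lambda$ with $K_t\leq\Lambda$ for all $t$, and lift the family to $X$.

Let $S\subset\R^{d+1}$ be the sphere of radius $10(d+1)$. It is disjoint from $[-9,9]^{d+1}$. Given $\varepsilon>0$, condition (H) provides a smooth $\varepsilon$-Lipschitz map
\[
y=(y_0,\dots,y_d):X\to S
\]
of non-zero degree, equal to $(10(d+1),0,\dots,0)$ outside a compact set $D$. Note that $\{y_0\leq9\}\subseteq D$. Choose a compactly supported $\zeta:X\to[0,1]$ equal to $1$ near $D$, and a connected relatively compact open set $\Omega\supset\supp\zeta$.

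By (E) we regard $\Omega$ as a subset of $\Sp$. After complex conjugation if necessary, $\alpha=f\alpha_{\rm st}$ on $\Omega$ with $f>0$. We extend $\hat\zeta:=\zeta/f$ to $\Sp$ by zero, and $y$ by its constant value. The degree of $y:\Sp\to S$ is non-zero.

A \textbf{profile} is a smooth function $\tau:[0,1]\times\Sp\to[-T,T]$. Write $K_\tau(s,x):=K_{\tau(s,x)}(s,x)$. For a profile $\tau$, a smooth function $a:\Sp\to[0,1]$ and $\delta\in(0,1]$, define Hamiltonians on $(\Sp,\alpha_{\rm st})$ by
\[
H_\tau:=\hat\zeta K_\tau+\delta\tau/T,\qquad P(a):=a\,(\Lambda\hat\zeta+2\delta)-\delta .
\]
By \eqref{eq:sign} we have $H_{-T}\leq-\delta=P(0)$ and $H_T\geq\delta$. Moreover
\begin{equation}\label{eq:compare}
H_\tau\leq P(a)\quad\text{if }\tau=-T\text{ wherever }a\neq1 .
\end{equation}

The choices are always made in the following order. First $\varepsilon$ is taken small. Then $y$, $\zeta$ and the embedding are fixed. Next $N$ is taken large enough for the finitely many compact families of Hamiltonians used below. Finally $\delta$ is taken small, so that in particular $\delta f$ is as $C^1$-small on $D$ as we wish.

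Near $D$, the isotopies of $H_\tau$ and $P(a)$ have $\alpha$-Hamiltonians
\[
K_\tau+\delta f\tau/T\qquad\text{and}\qquad\Lambda a+\delta f(2a-1).
\]
Suppose that $|d\tau|\leq1$, respectively $|da|\leq1$, on $D$; all norms refer to the metric of $X$. Then the contact vector field on $D$ is bounded by a constant $C$ independent of $y$. Since $dy=0$ outside $D$,
\begin{equation}\label{eq:osc}
y\text{ varies by at most }C\varepsilon<1\text{ along every trajectory.}
\end{equation}
In particular, a trajectory meeting $\{y_0\leq8\}$ stays in $D$.

Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,-8]$ and $\chi=1$ on $[-4,\infty)$. Put $a_0:=1$ and, for $0\leq k\leq d$,
\[
a_k^\pm:=a_k\,\chi(\pm y_k),\qquad a_{k+1}:=a_k\,\chi(y_k)\chi(-y_k).
\]
Then $a_{d+1}=0$ and $a_k^++a_k^--a_{k+1}=a_k$. The function $a_k^\pm-a_{k+1}$ is supported in $\{\pm y_k\geq4\}$. Apply Proposition \ref{prop:exc} to the family
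\[
P\big(a_{k+1}+\lambda(a_k^+-a_{k+1})+\mu(a_k^--a_{k+1})\big).
\]
Its hypothesis holds by \eqref{eq:osc}. We obtain connecting maps
\[
\partial_k:\Hg_*(W(P(a_k)))\to\Hg_{*-1}(W(P(a_{k+1}))),\qquad 0\leq k\leq d.
\]

For $H=0$ the function $F_0$ is a quadratic form. Its kernel $E^0\cong\R^{2n}$ consists of the constant sequences. Let $E^+$ be the sum of its positive eigenspaces, of dimension $m=n(N-1)\geq2$. Write $S^+$ and $\widehat S$ for the unit spheres of $E^+$ and $E^+\oplus E^0$. The next proposition is the key to the paper.

\begin{prop}\label{prop:key}
For small $\varepsilon$ and $\delta$ we have $\widehat S\subseteq W(\delta)$, and the fundamental class $u$ of $\widehat S$ satisfies
\[
\partial_d\cdots\partial_1\partial_0\,u\neq0\quad\text{in }\Hg_{m-1}(W(-\delta)).
\]
\end{prop}

\begin{proof}
Identify rays in $E^0$ with points of $\Sp$. For open $U\subseteq\Sp$ let $J(U)$ be the set of $v+x\in\widehat S$, with $v\in E^+$ and $x\in E^0$, such that $|v|>\frac12$ or the ray of $x$ lies in $U$. This open set is homotopy equivalent to the join $S^+*U$, and $J$ preserves unions and intersections.

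By \eqref{eq:var}, for an autonomous $G$ we have, uniformly on $M$,
\[
F_{\delta G}(e)=F_0(e)+\frac{\delta}{N}\sum_jG(q_{j+1},p_j)+o(\delta).
\]
On $\widehat S$ the form $F_0$ is positive except where $v=0$. Hence, if $G>0$ on $\overline U$, then $J(U)\subseteq W(\delta G)$ for small $\delta$. In particular $\widehat S\subseteq W(\delta)$. Since $P(a)\geq\delta(2a-1)$, we also get $J(U)\subseteq W(P(a))$ for small $\delta$ whenever $a=1$ on $\overline U$.

Consider the open subsets
\[
A_k:=\{z\in S:|z_i|<4\text{ for }i<k\},\qquad A_k^\pm:=A_k\cap\{\pm z_k>-4\}.
\]
They satisfy $A_k^+\cup A_k^-=A_k$, $A_k^+\cap A_k^-=A_{k+1}$ and $A_{d+1}=\emptyset$. By the previous paragraph, the square formed by the sets $J(y^{-1}A_{k+1})$, $J(y^{-1}A_k^\pm)$, $J(y^{-1}A_k)$ includes into the square defining $\partial_k$. So we may compute $\partial_d\cdots\partial_0u$ with the Mayer--Vietoris maps of these open sets.

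Define $J(A)$ for open $A\subseteq S$ in the same way, inside the join $S^+*S$. The join of the identity with $y$ has degree $\deg y$. It maps $J(y^{-1}A)$ into $J(A)$ and is the identity on $S^+$. Projection to the first $k$ coordinates shows that $A_k\simeq S^{d-k}$ and that $A_k^\pm$ is contractible. Thus $J(A_k)\simeq S^{m+d-k}$, the sets $J(A_k^\pm)$ are contractible, and the Mayer--Vietoris maps in the target are isomorphisms in top degree. Both copies of $J(\emptyset)$ deformation retract to $S^+$. By naturality,
\[
\partial_d\cdots\partial_0\,u=\pm\deg y\cdot[S^+].
\]
This class is non-zero, because $W(-\delta)\subseteq W(0)$ and $W(0)$ deformation retracts to $S^+$.
\end{proof}

To use this we must control the discriminant loops of $H_\tau$.

\begin{lem}\label{lem:cpt}
Let $I\subseteq[-T,T]$ be compact and let $r>0$. There is $\eta>0$, independent of $y$, $\zeta$ and the embedding, with the following property. Suppose that $\|\delta f\|_{C^1(D)}\leq\eta$ and that $\gamma\subseteq D$ is a discriminant loop of $H_\tau$. Suppose that for some $t\in I$ we have $|\tau-t|\leq\eta$ and $|d\tau|\leq\eta$ along $\gamma$. Then for some $t'\in I$ there is a discriminant loop $\gamma'$ of $K_{t'}$ in $X$ with $\dist(\gamma(s),\gamma'(s))<r$ for all $s$.
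\end{lem}

\begin{proof}
The contact vector field of $G$ and the function $R_\alpha G$ depend only on the $1$-jet of $G$. Along $\gamma$, the $1$-jet of the $\alpha$-Hamiltonian differs from that of $K_t$ by $O(\eta)$. Suppose there were counterexamples with $\eta\to0$. After applying deck transformations and passing to a subsequence, the numbers $t$ converge to some $t'\in I$ and the loops converge uniformly. The limit is a discriminant loop of $K_{t'}$ in $X$, which is a contradiction.
\end{proof}

We now specify the family $K_t$. The following construction makes sense for any $(\Sigma,\alpha)$. Let $\psi_s$ be a contact isotopy from the identity to $\psi$, with Hamiltonian $h$. Choose $c_0>\max|R_\alpha h|$ and put $\vartheta(s):=(e^{c_0s}-1)/(e^{c_0}-1)$. The isotopy $s\mapsto\phi^\alpha_{t\vartheta(s)}\circ\psi_s$ ends at $\phi^\alpha_t\circ\psi$, and its Hamiltonian is
\begin{equation}\label{eq:K}
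K_t(s,x)=t\dot\vartheta(s)+h\big(s,\phi^\alpha_{-t\vartheta(s)}(x)\big).
\end{equation}
We have $\partial_tK_t\geq\dot\vartheta-c_0\vartheta>0$, and $K_t\to\pm\infty$ uniformly as $t\to\pm\infty$. In particular $H_\tau$ is increasing in $\tau$. Let $\Spec$ be the set of $t\in\R$ for which $K_t$ has a discriminant loop \emph{in $X$}. Such a loop starts above a translated point of $\psi$.

\begin{prop}\label{prop:count}
If $\psi$ has finitely many translated points, then $\Spec$ has at least $d+1$ elements.
\end{prop}

\begin{proof}
Suppose not. Choose numbers $t_1>\dots>t_d$ which include all of $\Spec$. Choose $T\geq1$ such that they lie in $(-T,T)$ and \eqref{eq:sign} holds.

\emph{Step 1: separating the loops.} Let $\mathcal O_k$, $0\leq k<d$, be the possibly empty set of discriminant loops of $K_{t_{k+1}}$ in $X$. It is finite modulo deck transformations. So there is $r>0$, less than half the injectivity radius, such that distinct loops in $\mathcal O_k$ are at distance at least $5r$ at every time $s$.

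For $\gamma\in\mathcal O_k$ let $\beta_\gamma(s,x)\in[0,1]$ be a fixed smooth function of $\dist(x,\gamma(s))$, equal to $1$ up to distance $3r/2$ and to $0$ from distance $2r$ on. Put $\iota_\gamma:=1$ if $y_k(\gamma(0))\geq0$, and $\iota_\gamma:=0$ otherwise. Let $\nu:\R\to[0,1]$ be smooth, with $\nu=0$ on $(-\infty,-\frac12]$ and $\nu=1$ on $[\frac12,\infty)$. Define on $[0,1]\times X$
\[
w_k:=\nu(y_k)+\sum_{\gamma\in\mathcal O_k}\beta_\gamma\cdot\big(\iota_\gamma-\nu(y_k)\big).
\]
The loops have bounded length. Hence for small $\varepsilon$ the function $w_k$ has these properties:
\begin{itemize}
\item $0\leq w_k\leq1$, with $w_k=0$ on $\{y_k\leq-1\}$ and $w_k=1$ on $\{y_k\geq1\}$;
\item $w_k$ is identically $0$ or identically $1$ within distance $3r/2$ of each $\gamma\in\mathcal O_k$;
\item $|dw_k|\leq L$, where $L$ is independent of $y$.
\end{itemize}

Choose $\eta\leq1$ such that Lemma \ref{lem:cpt} holds for this $r$ and each $I=\{t_j\}$. Choose $\kappa>0$ such that $4\kappa(1+L)\leq\eta$ and the intervals $[t_j-2\kappa,t_j+2\kappa]$ are disjoint and contained in $(-T,T)$.

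\emph{Step 2: slow profiles.} Call a profile \textbf{slow} if it is the composition of $y$ with a smooth function on $S$ which does not depend on $\varepsilon$. Its differential is $O(\varepsilon)$, and so is its variation along the trajectories in \eqref{eq:osc}. The compact set
\[
I_\kappa:=\{t\in[-T,T]:|t-t_j|\geq\kappa/2\text{ for all }j\}
\]
is disjoint from $\Spec$. Lemma \ref{lem:cpt} with $I=I_\kappa$ and Lemma \ref{lem:deform} therefore give the following, for small $\varepsilon$ and $\delta$.
\begin{itemize}
\item[$(*)$] Let $\tau\leq\tilde\tau$ be slow profiles which agree outside a closed subset $B$ of $\{y_0\leq8\}$. If $[\tau(x),\tilde\tau(x)]\subseteq I_\kappa$ for all $x\in B$, then $W(H_\tau)\subseteq W(H_{\tilde\tau})$ is a homotopy equivalence.
\end{itemize}
Indeed, no discriminant loop of the linearly interpolated profiles can meet $B$.

\emph{Step 3: the induction.} For $0\leq k\leq d$ we construct a slow profile $\tau_k$ and a class $u_k\in\Hg_*(W(H_{\tau_k}))$ such that:
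\begin{itemize}
\item[(a)] $\tau_k=-T$ outside $\{|y_i|\leq4\text{ for all }i<k\}$, so that $H_{\tau_k}\leq P(a_k)$;
\item[(b)] $\tau_k\leq t_k-\kappa$ if $k\geq1$;
\item[(c)] $u_k$ maps to $\partial_{k-1}\cdots\partial_0u$ in $\Hg_*(W(P(a_k)))$.
\end{itemize}
Start with $\tau_0:=T$ and $u_0:=u$, which is possible since $H_T\geq\delta$. Suppose $\tau_k$ and $u_k$ have been constructed for some $k<d$. Write $t:=t_{k+1}$ and $w:=w_k$.

For $\ell\in\R$ fix a smooth truncation $g_\ell:\R\to\R$ with $g_\ell(z)=z$ for $z\leq \ell-\kappa/2$, and $\ell-\kappa/2\leq g_\ell(z)\leq\min(z,\ell)$ for $z\geq \ell-\kappa/2$. Define slow profiles $\tau''\leq\tau'\leq\tau_k$ by
\[
\tau':=\tau_k-\chi(y_k)\chi(-y_k)\big(\tau_k-g_{t+\kappa}(\tau_k)\big),\qquad\tau'':=g_{t-\kappa}(\tau').
\]
The profiles $\tau'$ and $\tau_k$ agree outside $B:=\{|y_k|\leq8,\ \tau_k\geq t+\kappa/2\}$. This set lies in $\{y_0\leq8\}$, by (a) if $k\geq1$. On $B$ both profiles take values in the interval $[t+\kappa/2,\max\tau_k]$, which lies in $I_\kappa$ by (b) and the ordering of the $t_j$. By $(*)$, the class $u_k$ comes from a class $u'\in\Hg_*(W(H_{\tau'}))$.

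Put $c:=\tau'-\tau''\geq0$. Then
\begin{equation}\label{eq:thin}
t-\tfrac32\kappa\leq\tau''\leq\tau'\leq t+\kappa\quad\text{on }\supp c\cap\{|y_k|\leq4\}.
\end{equation}
Define
\begin{align*}
\tau_{k+1}&:=-T+\chi(2y_k)\chi(-2y_k)\,(\tau''+T),\\
b^+&:=\big(1-\chi(-2y_k)\big)(\tau''+T)+wc,\\
b^-&:=\big(1-\chi(2y_k)\big)(\tau''+T)+(1-w)c.
\end{align*}
The function $wc$ extends smoothly to $\Sp$, since it equals $c$ where $y_0>4$. We have $b^\pm\geq0$ and $\tau_{k+1}+b^++b^-=\tau'$. The profile $\tau_{k+1}$ is slow and satisfies (a) and (b).

We claim that the profiles $\tau^{\lambda\mu}:=\tau_{k+1}+\lambda b^++\mu b^-$ give a family satisfying the hypothesis of Proposition \ref{prop:exc}, with $C_1=\supp b^+$ and $C_2=\supp b^-$. The form $dw$ is supported in $\{|y_k|\leq1\}$, where $c\leq3\kappa$ by \eqref{eq:thin}. Hence, for small $\varepsilon$,
\[
|d\tau^{\lambda\mu}|\leq3\kappa L+O(\varepsilon)\leq\eta,
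\]
and \eqref{eq:osc} applies.

Suppose that a discriminant loop $\gamma$ of $H_{\tau^{\lambda\mu}}$ meets both $C_1\subseteq\{y_k\geq-1\}$ and $C_2\subseteq\{y_k\leq1\}$. By \eqref{eq:osc} it lies in $\{|y_k|<2\}$. In this region
\[
b^+=wc,\qquad b^-=(1-w)c,\qquad\tau''\leq\tau^{\lambda\mu}\leq\tau'.
\]
So $\gamma$ meets $\supp c$. It therefore meets $\{y_0\leq8\}$, by (a) if $k\geq1$, and so lies in $D$. Since $\tau'$ and $\tau''$ are slow, \eqref{eq:thin} gives $|\tau^{\lambda\mu}-t|\leq2\kappa\leq\eta$ along all of $\gamma$, for small $\varepsilon$. By Lemma \ref{lem:cpt}, $\gamma$ stays within distance $r$ of a loop in $\mathcal O_k$. Thus $w\equiv0$ or $w\equiv1$ near the graph of $\gamma$. In the first case $\gamma$ misses $C_1$, and in the second it misses $C_2$. This contradiction proves the claim.

The resulting excisive square has a connecting map $\partial$, and we put
\[
u_{k+1}:=\partial u'\in\Hg_*(W(H_{\tau_{k+1}})).
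\]
All four corner profiles equal $-T$ wherever $\tau_k$ does. In addition $\tau^{10}=-T$ on $\{y_k\leq-4\}$, $\tau^{01}=-T$ on $\{y_k\geq4\}$, and $\tau^{00}=-T$ on both sets. By \eqref{eq:compare}, the square includes into the square defining $\partial_k$. Naturality gives (c), which completes the induction.

\emph{Step 4: conclusion.} By (a) and (b), statement $(*)$ applies to the profiles $-T\leq\tau_d$, with $B=\{|y_0|\leq4\}$. Thus $u_d$ comes from $W(H_{-T})$, which is contained in $W(P(0))\subseteq W(P(a_d^-))$. The map $\partial_d$ vanishes on such classes. So (c) gives $\partial_d\cdots\partial_0u=0$, contradicting Proposition \ref{prop:key}.
\end{proof}

\begin{prop}\label{prop:order}
A contact manifold with a large standard cover is orderable.
\end{prop}

\begin{proof}
Suppose not. Then there is a smooth family of based loops $\theta^t_s$ of contactomorphisms, $t\in[-1,1]$, with $\theta^{-1}$ constant and $\theta^1$ positive. Choose $\kappa>0$ smaller than the minimum of the Hamiltonian of $\theta^1$ and than every period of the Reeb flow. Let $K_t$ now be the Hamiltonian of $s\mapsto\phi^\alpha_{-\kappa s}\circ\theta^t_s$. This family satisfies \eqref{eq:sign} with $T=1$. No $K_t$ has a discriminant loop, since the time-one map is always $\phi^\alpha_{-\kappa}$.

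Consider the profiles $\tau_\lambda:=1-2\lambda\chi(-y_0)$, $\lambda\in[0,1]$. They are independent of $\lambda$ outside $\{y_0\leq8\}$. By \eqref{eq:osc} and Lemma \ref{lem:cpt}, for small $\varepsilon$ and $\delta$ no discriminant loop of $H_{\tau_\lambda}$ meets this set. The isotopy of Lemma \ref{lem:deform} then moves $\widehat S\subseteq W(H_{\tau_0})$ into $W(H_{\tau_1})$, staying inside $W(P(1))$. But $W(H_{\tau_1})\subseteq W(P(a_0^+))$ by \eqref{eq:compare}. Hence $\partial_0u=0$, contradicting Proposition \ref{prop:key}.
\end{proof}

We next verify (E) and (H) in dimension $3$. Lipschitz maps can be smoothed, so (H) is invariant under bi-Lipschitz homeomorphisms.

\begin{lem}\label{lem:sum}
If the universal cover $X_0$ of $\Sigma_0$ is hyperspherical, then so is the universal cover $X$ of $\Sigma_0\#\Sigma_1$.
\end{lem}

\begin{proof}
Let $Y\subset X$ be a component of the preimage of the punctured $\Sigma_0$. Collapsing each boundary sphere to a point gives a Lipschitz map $Y\to X_0$. Compose it with an $\varepsilon$-Lipschitz map $X_0\to S^d$ as in (H), equal to $z_\infty$ outside a compact set.

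As $X$ is simply connected, each component of $X\setminus Y$ is attached along a single sphere, on which our map has a constant value $z$. Extend the map over this component as a function of the distance to that sphere: follow a minimal geodesic from $z$ to $z_\infty$ at speed $\varepsilon$, and then stay at $z_\infty$. Only finitely many spheres have $z\neq z_\infty$. So the extension is $O(\varepsilon)$-Lipschitz and constant outside a compact set. Its degree is unchanged, since the added pieces map into arcs.
\end{proof}

\begin{lem}\label{lem:three}
A closed universally tight $3$-manifold with an aspherical prime summand has a large standard cover.
\end{lem}

\begin{proof}
By prime decomposition and geometrization, $X$ is a tree of punctured copies of $S^3$, $\R^3$ and $S^2\times\R$ glued along spheres. So any compact subset lies in the interior of a compact submanifold diffeomorphic to $S^3$ minus finitely many open balls. Make its boundary spheres convex. Since $X$ is tight, their dividing sets are connected, and after a small isotopy they can be capped with standard Darboux balls; see \cite[Chapter 4]{Gei}. The resulting $S^3$ is tight, because the caps can be shrunk by a contact isotopy until they miss any given disc. It is therefore standard, by Eliashberg's theorem \cite{Eli}. This proves (E).

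For (H), Lemma \ref{lem:sum} lets us assume that $\Sigma$ is aspherical. Hadamard manifolds are hyperspherical, since $\exp^{-1}$ is $1$-Lipschitz. Kapovich and Leeb \cite{KL} proved that the universal cover of a closed Haken manifold which is neither Nil nor Sol is bi-Lipschitz homeomorphic to a Hadamard manifold. By geometrization, every closed aspherical $3$-manifold is hyperbolic or finitely covered by a Haken manifold. So only Nil and Sol remain. Both have global coordinates $x_1,x_2,x_3$ such that $dx_1$ is bounded and $dx_2,dx_3$ are bounded on each slab $\{|x_1|\leq c\}$. Hence there are coordinate boxes whose rescaling to the unit cube has arbitrarily small differential. Collapsing the complement of such a box gives (H).
\end{proof}

The remaining three-dimensional case rests on the following result of Cant, Kilgore and Zhang \cite[\S1.2]{CKZ}, stated in the special case we need.

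\begin{thm}[\cite{CKZ}]\label{thm:CKZ}
Let $p$ be prime. Let $\Z/p$ act on a Liouville domain $V$, preserving the Liouville form, freely on $\partial V$ and with a fixed point. Suppose that $\mathrm{SH}(V;\Z/p)=0$. Then $\partial V/(\Z/p)$ is orderable. Moreover its contact isotopies carry a monotone integer-valued invariant which is unbounded above. This invariant is constant along any path of isotopies none of which has a discriminant loop lifting to a loop in $\partial V$ that is contractible in $V$.
\end{thm}

\begin{lem}\label{lem:torsion}
Let $(\Sigma,\xi)$ be a universally tight $3$-manifold with no aspherical prime summand and with non-free fundamental group. Then it is orderable, and for every $\alpha$ and every isotopy the set $\Spec$ is infinite.
\end{lem}

\begin{proof}
The group $\pi_1(\Sigma)$ is the free product of a free group and non-trivial finite groups $\Gamma_1,\dots,\Gamma_l$, with $l\geq1$. Map it onto $\prod\Gamma_i$, and let $\Sigma'$ be the finite cover corresponding to the preimage of a subgroup $\Z/p\subseteq\Gamma_1$. The prime summands of $\Sigma'$ are copies of $S^1\times S^2$ and at least one lens space, and all the lens spaces have fundamental group $\Z/p$.

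By \cite{Col}, the contact structure on $\Sigma'$ is a connected sum of tight structures on these summands. They are universally tight, by the capping argument of Lemma \ref{lem:three}. So $S^1\times S^2$ is standard \cite{Eli}, and each lens space is a quotient of the standard $S^3$ by a free unitary action \cite{Hon}. Thus $\Sigma'=\partial V/(\Z/p)$, where $V$ is obtained from $4$-balls with unitary actions by attaching free orbits of Weinstein $1$-handles. We have $\mathrm{SH}(V;\Z/p)=0$ by \cite{Cie}, and $\pi_1(\partial V)\to\pi_1(V)$ is an isomorphism.

Theorem \ref{thm:CKZ} shows that $\Sigma'$ is orderable. Contractible positive loops lift to finite covers, so $\Sigma$ is orderable too. Now lift the family \eqref{eq:K} to $\Sigma'$. It eventually dominates any given Hamiltonian, so its invariant tends to infinity with $t$. The invariant is constant on intervals disjoint from $\Spec$, because loops in $\partial V$ which are contractible in $V$ lift to loops in $X$. Hence $\Spec$ is unbounded.
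\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:three}, either $(\Sigma,\xi)$ has a large standard cover or Lemma \ref{lem:torsion} applies. In both cases, if $\psi$ has finitely many translated points then $\Spec$ has at least $2n$ elements; in the first case this is Proposition \ref{prop:count}.

\medskip
(1.) If $\psi$ had no translated point, $\Spec$ would be empty.

\medskip
(2.) Suppose $\psi$ has fewer than $2n$ translated points. Then two distinct values $t,t'\in\Spec$ arise from the same translated point $x$. The lifted isotopies commute with deck transformations, so we may assume that both loops start at the same lift $\tilde x$. Then $\phi^\alpha_{t-t'}(\tilde x)=\tilde x$. Hence $x$ lies on a contractible closed Reeb orbit.

\medskip
(3.) Call $(x,t)$ a \textbf{translated pair} of $\psi$ if $\phi^\alpha_t\psi(x)=x$ and $\rho(x)=1$. Call it \textbf{non-degenerate} if the map $(x,t)\mapsto(x,\phi^\alpha_t\psi(x),\rho(x))$ is transverse there to $\Delta\times\{1\}$, where $\Delta\subset\Sigma\times\Sigma$ is the diagonal. Non-degenerate pairs persist under small perturbations of $\psi$.

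Let $A$ be the differential, at a point above $x$, of the lift of $\phi^\alpha_t\psi$ to the symplectization. It fixes the Liouville vector, and non-degeneracy means that this vector spans $\ker(A-\mathrm{id})$. Such maps are dense in the connected group of linear symplectic maps fixing that vector, since they form a non-empty Zariski open set. Every element of this group near the identity is realized by a small contact Hamiltonian vanishing to first order at $x$. Hence any translated pair can be made non-degenerate by an arbitrarily small perturbation of $\psi$.

Let $\mathcal U_k$ be the open set of $\psi$ having $k$ non-degenerate pairs with distinct points. By (1.), $\mathcal U_1$ is dense. We show that $\mathcal U_k\subseteq\overline{\mathcal U_{k+1}}$, and then Baire's theorem finishes the proof.

Let $\psi\in\mathcal U_k$, and let $(x,t)$ be one of its $k$ pairs. The periodic points of the Reeb flow form an $F_\sigma$ set with empty interior, and recurrent points are residual by Poincar\'e recurrence. So non-periodic recurrent points are dense. A point can be moved to any nearby point by a $C^\infty$-small contactomorphism with conformal factor $1$ at that point. Composing $\psi$ on both sides with such maps, we may assume that $x$ is non-periodic and recurrent.

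Then $\psi(x)=\phi^\alpha_{-t}(x)$ is recurrent too. So there are $s_i\to\infty$ and contactomorphisms $\varphi_i\to\mathrm{id}$ which send $\psi(x)$ to $\phi^\alpha_{s_i}\psi(x)$ with conformal factor $1$. Now $(x,t-s_i)$ is a translated pair of $\varphi_i\psi$. For large $i$ the $k$ old pairs persist, and $(x,t)$ continues to a pair $(x_i,t_i')$ with $t_i'$ close to $t$. We have $x_i\neq x$, since $x$ is not periodic. Making the new pair non-degenerate gives an element of $\mathcal U_{k+1}$ arbitrarily close to $\psi$.

\medskip
(4.) This is Proposition \ref{prop:order} together with Lemma \ref{lem:torsion}.
\end{proof}

\end{document}
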